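\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\inr}[1]{\langle #1\rangle}

\title{Matrix martingales with an adaptive variance profile:\\
concentration without the logarithmic factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $n\times n$ random matrices whose entries are orthogonal martingales in continuous time. The variance profile of such a matrix is random, and it may react to the whole past. Matrix Freedman inequalities bound the spectral norm with a leading term of order $\sigma\sqrt{\log n}$, where $\sigma^2$ is the largest row sum of the predictable quadratic variations. We prove that the logarithm can be removed: the norm is at most $(2+\eps)\sigma+C_\eps b\log^2 n$, where $b$ bounds the jumps and the standard deviation of one entry. The constant $2$ is attained whenever the rows are balanced and $\sigma\gg b\log^2n$. For continuous martingales, we show that the inequality of Bandeira and van Handel for independent entries remains true up to a power of $\log\log n$, and that it is false without such a factor. The results apply to counting processes with arbitrary predictable intensities and to adaptively generated graphs.
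\end{abstract}

\section{Introduction}

The basic matrix concentration inequalities bound the norm of an $n\times n$ random matrix by a standard deviation $\sigma$ multiplied by $\sqrt{\log n}$. They were obtained for independent sums in~\cite{AW,Tropp12} and for discrete-time martingales in~\cite{Oliveira,Tropp11}. Bacry, Ga\"iffas and Muzy~\cite{BGM} established them in continuous time, with a view to the statistics of time-dependent systems. They point out that the logarithm is absent from the bounds of Seginer~\cite{Seginer} and Lata{\l}a~\cite{Latala} for matrices with independent entries.

Under independence, this logarithm is now well understood. Bandeira and van Handel~\cite{BvH} proved that a symmetric matrix $X$ with independent centered Gaussian entries satisfies
\begin{equation}\label{eq:bvh}
\E\|X\|\le(2+\eps)\sigma+C_\eps\, b\sqrt{\log n},
\end{equation}
where $\sigma^2$ is the largest row sum of the variances and $b^2$ is the largest variance. Sparse and dimension-free versions are given in~\cite{BBK,LvHY}, and general Gaussian matrices and independent sums are treated in~\cite{BBvH,BrvH,BKNPW}. For martingales, Tropp~\cite[Theorem~5.2]{Tropp26} recently obtained a comparison with a Gaussian matrix whose covariance is fixed in advance.

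These results do not reach the feature that makes martingales useful, namely that the variances depend on the past. In a network of interacting point processes, or in a sequential experiment, the pairs $(i,j)$ that become active are determined by earlier outcomes. The rule that selects them may even try to increase the norm. To our knowledge, only bounds of order $\sigma\sqrt{\log n}$ are available in this generality.

In this paper we remove the logarithm for matrices whose entries are orthogonal martingales, with no assumption on how their variances are chosen. Theorem~\ref{thm:main} bounds the norm by $(2+o(1))\sigma$ as soon as $\sigma\gg b\log^2n$. Theorem~\ref{thm:semi} shows that, if the rows are balanced, no adaptive rule can alter the semicircle law or move its edges. For continuous martingales, Theorem~\ref{thm:cont} gives the order of magnitude in~\eqref{eq:bvh} in every regime, up to a power of $\log\log n$. Proposition~\ref{prop:lower} shows that adaptivity does cost such a power.

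Section~\ref{sec:main} contains the notation, the results and a comparison with earlier work. Section~\ref{sec:ex} gives examples. The tools are collected in Appendix~\ref{app:tools}, and the proofs occupy Appendices~\ref{app:main}, \ref{app:G} and~\ref{app:cont}.

\section{Main results}\label{sec:main}

\subsection{Probabilistic background and notations}

\paragraph{Probabilistic background.}
The filtration $(\cF_t)_{t\ge0}$ satisfies the usual conditions, and martingales are c\`adl\`ag. We write $[\cdot,\cdot]$ for quadratic covariation, $\inr{\cdot}$ for predictable quadratic variation, and $N^c$ for the continuous martingale part of $N$. For complex $N$, $\inr N$ is the sum of the brackets of the real and imaginary parts. We refer to~\cite{JS} for It\^o's formula and for compensators of jump measures.

\paragraph{Notations.}
We denote by $\|\cdot\|$ the Euclidean norm of a vector and the operator norm of a matrix, and by $\preceq$ the semidefinite order. Scalars are identified with multiples of the identity. We set $\Im A=(A-A^*)/2\ii$, and $A_{JJ}$ is the principal submatrix indexed by $J$. For $i\ne j$, let $H_{ij}=e_ie_j^\top+e_je_i^\top$. The letters $C$ and $c$ denote positive absolute constants whose values may change.

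\paragraph{The matrix martingale $Z_t$.}
We consider the following class.

\begin{assumption}\label{ass}
$Z_t$ is a real symmetric $n\times n$ local martingale, $n\ge2$, with $Z_0=0$ and zero diagonal. Moreover:
\begin{itemize}
\item $[Z_{ij},Z_{kl}]=0$ whenever $\{i,j\}\ne\{k,l\}$;
\item the jumps of the entries are bounded in absolute value by a constant $b>0$;
\item the processes $S_{ij}(t)=\inr{Z_{ij}}_t$ are continuous.
\end{itemize}
\end{assumption}

The matrix $(S_{ij}(t))$ is the \emph{variance profile}. Let $V_t$ be the diagonal matrix with entries $\sum_jS_{ij}(t)$, and set
\[
\sigma^2(Z_t)=\max_i\sum_jS_{ij}(t),\qquad \sigma_*^2(Z_t)=\max_{i,j}S_{ij}(t).
\]
The first quantity is the variance term of~\cite{BGM}. Assumption~\ref{ass} covers the martingales $\int_0^tC_s\odot dM_s$ studied there, where $\odot$ is the entrywise product, $C_s$ is bounded and predictable, and the entries of $M$ are independent Brownian motions or compensated counting processes without common jumps. A rectangular matrix $X$ is replaced by $\left(\begin{smallmatrix}0&X\\X^\top&0\end{smallmatrix}\right)$. A nonzero diagonal can be bounded separately by the scalar Freedman inequality.

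\subsection{Matrix martingales with jumps}

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{ass} holds. For all $t,\sigma>0$, $\eps\in(0,1]$ and $x\ge\log n$,
\[
\P\Big[\sup_{s\le t}\|Z_s\|>(2+\eps)\sigma+C\eps^{-5}bx^2,\quad \sigma(Z_t)\le\sigma,\quad \sigma_*(Z_t)\le b\Big]\le e^{-x}.
\]
\end{theorem}

No independence is assumed, and the profile is constrained only through its row sums and its largest entry. The next result shows that the constant $2$ is exact for every adaptive rule that balances the rows.

\begin{theorem}\label{thm:semi}
For each $n$, let $Z$ satisfy Assumption~\ref{ass} with $b=b_n$, and fix a time $t=t_n$. Suppose that, as $n\to\infty$,
\[
\P[\sigma_*(Z_t)\le b_n]\to1,\qquad \|\sigma_n^{-2}V_t-1\|\to0\ \text{in probability},\qquad b_n\log^2n=o(\sigma_n).
\]
Then the empirical spectral distribution of $Z_t/\sigma_n$ converges in probability to the semicircle law on $[-2,2]$. Its extreme eigenvalues converge in probability to $-2$ and $2$.
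\end{theorem}

Both theorems are proved in Appendix~\ref{app:main}.

\subsection{Continuous matrix martingales}

For continuous martingales we can reach the regime $\sigma\approx b\sqrt{\log n}$, in which the two terms of~\eqref{eq:bvh} are comparable.

\begin{theorem}\label{thm:cont}
Suppose that Assumption~\ref{ass} holds and that $Z$ is continuous. For all $t,\sigma,b>0$ and $x\ge\max(\log n,3)$,
\[
\P\Big[\sup_{s\le t}\|Z_s\|>C(\log x)^5\big(\sigma+b\sqrt x\big),\quad \sigma(Z_t)\le\sigma,\quad \sigma_*(Z_t)\le b\Big]\le e^{-x}.
\]
In particular, if the two constraints hold almost surely and $\log n\ge3$, then
\[
\E\sup_{s\le t}\|Z_s\|\le C(\log\log n)^5\big(\sigma+b\sqrt{\log n}\big).
\]
\end{theorem}

One might expect~\eqref{eq:bvh} to hold with no loss at all. It does not.

\begin{proposition}\label{prop:lower}
For each large $n$, there are a continuous martingale satisfying Assumption~\ref{ass} and a time $t$ such that $\sigma_*(Z_t)\le1$ and $\sigma(Z_t)\le\sqrt{\log n}$ almost surely, while
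\[
\P\Big[\|Z_t\|\ge\tfrac12\sqrt{\log n\,\log\log n}\Big]\to1 .
\]
\end{proposition}

These two results are proved in Appendix~\ref{app:cont}.

\subsection{Discussion}

For the martingales above, the inequalities of~\cite{BGM} give a bound of order $\sigma\sqrt{\log n}+b\log n$. Theorem~\ref{thm:main} replaces the first term by $2\sigma$ at the price of a larger second term. The theorem does not follow by comparison with a fixed Gaussian matrix. Suppose that each row has $d\ll n$ entries of variance $b^2$, at positions that cannot be predicted. A fixed Gaussian matrix that dominates the profile must give variance $b^2$ to most entries, so its norm has order $b\sqrt n$ instead of $b\sqrt d$. The usual trace method also fails. An entry that occurs once in a closed walk no longer makes the expectation vanish, because later entries depend on it. Semicircle laws under martingale-type conditions were proved in~\cite{GNT}, with conditional variances close to deterministic ones.

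When the rows are not balanced, Theorem~\ref{thm:main} is still accurate within a factor $2$. Indeed, the scalar Freedman inequality first bounds all entries by $Cbx$. Applying it next to the martingales $\sum_j(Z_{ij}^2-S_{ij})$ gives
\[
\|Z_t\|^2\ge\sigma^2(Z_t)-C(b\sigma x^{3/2}+b^2x^2)
\]
under the same constraints, outside an event of probability $e^{-x}$. We do not claim that the exponents in the error terms are optimal. In particular, we leave open the best power of $\log\log n$ in Theorem~\ref{thm:cont}, which lies between $1/2$ and $5$. Our results concern orthogonal entries, and not the general linear transformations allowed in~\cite{BGM}.

The proof of Theorem~\ref{thm:main} has two steps. First, we construct an approximate resolvent that is an exact martingale. This is a version of the random characteristics of von Soosten and Warzel~\cite{vSW}. The new point is that its quadratic variation can be bounded for an arbitrary adaptive profile, by maximal inequalities. Second, we exclude outliers by applying It\^o's formula to a trace exponential, as in~\cite{BGM}. Our trace exponential is that of a larger operator, in which the unused variance of each row is coupled to a semicircular variable. Completing a graph by trees, as in~\cite{BHY}, is a related device. Theorem~\ref{thm:cont} also uses flat vectors with connected support, following Bilu and Linial~\cite{BL}. Here the supports are not known in advance, and we encode them by the order in which their components merge.

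\section{Some specific examples}\label{sec:ex}

\subsection{Counting processes}

Let $N_t$ be an $n_1\times n_2$ matrix of counting processes without common jumps, with arbitrary predictable intensities $\lambda_t$. Multivariate Hawkes processes are an example. Let $C_t$ be a predictable matrix with entries in $[-b,b]$, and set
\[
X_t=\int_0^tC_s\odot(dN_s-\lambda_s\,ds),\qquad W_t=\int_0^tC_s\odot C_s\odot\lambda_s\,ds .
\]
Theorem~\ref{thm:main}, applied to the symmetric dilation of $X$, gives the following counterpart of~\cite[Corollary~1]{BGM}.

\begin{corollary}
Let $\mathcal E$ be the event that all row and column sums of $W_t$ are at most $v$ and all its entries are at most $b^2$. For $\eps\in(0,1]$ and $x\ge\log(n_1+n_2)$,
\[
\P\Big[\sup_{s\le t}\|X_s\|>(2+\eps)\sqrt v+C\eps^{-5}bx^2,\quad\mathcal E\Big]\le e^{-x}.
\]
\end{corollary}

\subsection{Graphs grown by an attachment rule}

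Grow a multigraph on $n$ vertices by adding an edge between $i\ne j$ at rate $w_i(t)w_j(t)$. The weights $w_i\ge0$ are arbitrary predictable processes. They may, for instance, depend on the current degrees or on the current eigenvectors. Let $A_t$ be the adjacency matrix.

\begin{corollary}
Suppose that $\int_0^tw_i^2\,ds\le1$ and $\sum_{j\ne i}\int_0^tw_iw_j\,ds\le d$ for all $i$. For $\eps\in(0,1]$, with probability at least $1-1/n$,
\[
\lmin(A_t)\ge-(2+\eps)\sqrt d-C\eps^{-5}\log^2n .
\]
\end{corollary}

\begin{proof}
The compensator of $A_t$ is $\int_0^tww^\top ds$ with its diagonal removed. It is $\succeq-1$ and its entries are at most $1$. Apply Theorem~\ref{thm:main} to $A_t$ minus its compensator.
\end{proof}

\subsection{Random signs against an adaptive opponent}

An opponent builds a simple graph on $n$ vertices, of maximal degree at most $d$, one edge at a time. Each edge receives an independent uniform sign, which the opponent sees before choosing the next edge. Let $A$ be the final signed adjacency matrix.

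\begin{corollary}
For every strategy and $\log n\ge3$, we have $\E\|A\|\le C(\log\log n)^5(\sqrt d+\sqrt{\log n})$. If $d/\log^5n\to\infty$, then $\|A\|\le(2+o(1))\sqrt d$ with probability tending to one, with equality if the final graph is $d$-regular.
\end{corollary}

\begin{proof}
Run a Brownian motion for one unit of time on each chosen edge, and show the opponent the sign of its final value. Given the edges and the signs, the resulting matrix has mean $\sqrt{2/\pi}\,A$. Jensen's inequality and Theorem~\ref{thm:cont} give the first claim.

For the second, reveal each sign after an independent standard exponential time. Then $S_{ij}$ is the time spent waiting on the edge $ij$. With probability tending to one, the game ends by time $n^2$ and all $S_{ij}$ are at most $3\log n$. Also, each row sum differs from the corresponding degree by $o(d)$, uniformly. Apply Theorems~\ref{thm:main} and~\ref{thm:semi} with $b=\sqrt{3\log n}$.
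\end{proof}

\appendix

\section{Tools for the study of adaptive variance profiles}\label{app:tools}

\subsection{Two facts about martingales}

The following are standard forms of the energy and John--Nirenberg inequalities; see~\cite{DM}.

\begin{lemma}\label{lem:energy}
Let $g$ be a $\C^n$-valued martingale with $\|g(t)\|^2\le K$ for all $t$. Let $T$ be a stopping time and $\Gamma=\sum_i\sup_{t\ge T}|g_i(t)|^2$. Then $\E[\Gamma^2\mid\cF_T]\le32K^2$.
\end{lemma}

\begin{proof}
Set $B_t=\sum_i\sup_{T\le s\le t}|g_i(s)|^2$ for $t\ge T$, and $B_t=0$ before $T$. Doob's inequality, applied to each coordinate, gives $\E[B_\infty-B_{U-}\mid\cF_U]\le4K$ for every stopping time $U\ge T$. Since $B_\infty^2\le2\int(B_\infty-B_{t-})\,dB_t$, optional projection gives $\E[B_\infty^2\mid\cF_T]\le8K\,\E[B_\infty\mid\cF_T]\le32K^2$.
\end{proof}

\begin{lemma}\label{lem:JN}
Let $N$ be a bounded complex martingale with jumps at most $a$ in modulus. Suppose that $\E[\inr N_\infty-\inr N_T\mid\cF_T]\le a^2$ for every stopping time $T$. Then $\P[\sup_t|N_t-N_0|>6ap]\le e^{-p}$ for $p\ge1$.
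\end{lemma}

\begin{proof}
Let $T_0=0$, and let $T_{k+1}$ be the first time after $T_k$ at which $|N_t-N_{T_k}|\ge2a$. By Doob's inequality, $\P[T_k<\infty]\le4^{-k}$. Each displacement is at most $3a$. Take $k=\lceil p\rceil$.
\end{proof}

\subsection{A resolvent comparison}

Let $\rho$ be the semicircle law on $[-2,2]$ and $m(z)=\int(z-y)^{-1}\rho(dy)$. For $z=u+\ii\eta$ with $\eta>0$, write $m=m(z)$ and $\omega=-\Im m>0$. The relations $m+1/m=z$ and $|m|<1$ give
\begin{equation}\label{eq:m}
\omega=|m|^2(\eta+\omega),\qquad \kappa:=1+\frac\omega\eta=\frac1{1-|m|^2},\qquad |m'(z)|\le\kappa .
\end{equation}
If $\Im M\succeq a>0$, then $G=M^{-1}$ exists, $\|G\|\le1/a$, and the Ward identity holds:
\begin{equation}\label{eq:ward}
-\Im G=G^*(\Im M)G=G(\Im M)G^* .
\end{equation}

\begin{lemma}\label{lem:compare}
Let $0\le\gamma\le\eta\le1$ and $0<\delta\le\eta/16$. Let $X$ be real symmetric, and let $D$ be diagonal with $0\preceq D\preceq1$. Suppose that an invertible matrix $G$ satisfies
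\[
\|G^{-1}-(z-X-mD)\|\le8\delta,\qquad \max_{i,j}|G_{ij}-m\mathbf 1_{i=j}|\le2\delta .
\]
Set $R=(z-X-(m+\gamma)D)^{-1}$. Then every unit vector $w\in\C^n$ with at most two nonzero coordinates satisfies
\[
|w^*Rw-m|\le|m|^2\gamma\,(1+\gamma/\eta)+C\kappa\delta .
\]
\end{lemma}

\begin{proof}
Put $B=\Im R^{-1}=\eta+\omega D$, so that $\|B^{1/2}RB^{1/2}\|\le1$. The matrix $Q=G^{-1}-R^{-1}$ differs from $\gamma D$ by at most $8\delta$ in norm. Hence
\[
\|B^{-1/2}QB^{-1/2}\|\le a:=a_1+a_2,\qquad a_1=\frac\gamma{\eta+\omega}\le\frac\gamma\eta,\qquad a_2=\frac{8\delta}\eta\le\frac12 .
\]
We have $\Im G^{-1}\succeq(1-a_2)B$ and $|w^*Gw-m|\le4\delta$. By~\eqref{eq:ward}, both $\|B^{1/2}Gw\|^2$ and $\|B^{1/2}G^*w\|^2$ are at most $(\omega+4\delta)/(1-a_2)$. The identity $R-G=GQG+GQRQG$ now gives
\[
|w^*(R-G)w|\le\frac{a+a^2}{1-a_2}(\omega+4\delta)\le(a_1+a_1^2+Ca_2)(\omega+4\delta).
\]
It remains to note that $a_1\omega=|m|^2\gamma$ and $a_2\omega\le8\kappa\delta$.
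\end{proof}

\subsection{The second derivative of the trace exponential}

For a smooth function $g$, write $g[u,y]=(g(u)-g(y))/(u-y)$, extended by continuity. A \emph{spectral measure} will mean a compactly supported measure on the real line, with values in the positive semidefinite $n\times n$ matrices and with total mass the identity.

\begin{lemma}\label{lem:hess}
Let $f(u)=e^{\beta u}$ with $\beta>0$, let $\eta>0$, and let $\mu$ be a spectral measure. Set
\[
k(v)=\frac{v+\beta\eta^2/2}{v^2+\eta^2},\qquad \mathcal K(u)=\int k(u-y)\,\mu(dy).
\]
Then every real symmetric $H$ satisfies
\[
\frac12\iint f'[u,y]\,\tr\big(\mu(du)H\mu(dy)H\big)\le\int f'(u)\,\tr\big(\mu(du)H\mathcal K(u)H\big).
\]
\end{lemma}

\begin{proof}
Convexity of $f''$ gives $f'[u,y]\le\beta(f'(u)+f'(y))/2$. It follows that
\[
f'[u,y]\le f'(u)k(u-y)+f'(y)k(y-u).
\]
Integrate against $\tr(\mu(du)H\mu(dy)H)$, which is a positive symmetric measure.
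\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:semi}}\label{app:main}

Stop $Z$ at the first time at which $\sigma(Z_t)>\sigma$ or $\sigma_*(Z_t)>b$, and divide by $\sigma$. Since the profile is continuous, we may then assume that, for all $t$,
\begin{equation}\label{eq:norm}
V_t\preceq1,\qquad S_{ij}(t)\le s^2,\qquad|\Delta Z_{ij}(t)|\le s,\qquad\text{where } s=b/\sigma .
\end{equation}
The diagonal matrix $D_t=1-V_t$ records the variance that each row has not yet used.

Let $\nu_{ij}$ be the compensator of the jump measure of $Z_{ij}$, and let $\delta_0$ be the Dirac mass at $0$. Define
\[
\pi_{ij}(dt,dh)=h^2\nu_{ij}(dt,dh)+d\inr{Z_{ij}^c}_t\,\delta_0(dh).
\]
This measure is carried by $|h|\le s$, and its time marginal is $dS_{ij}$.

The first step is the next proposition, which is proved in Appendix~\ref{app:G}.

\begin{proposition}\label{prop:G}
There is an absolute constant $C_1$ with the following property. Assume~\eqref{eq:norm}. Let $z=u+\ii\eta$ with $0<\eta\le1$, let $p\ge1$, and suppose that $C_1\kappa sp\le\delta\le\eta/16$. Then there are a c\`adl\`ag process $G_t$ and a stopping time $T_z$ such that $\P[T_z<\infty]\le n^2e^{-p}$ and, for $t<T_z$,
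\[
\|G_t^{-1}-(z-Z_t-mD_t)\|\le4\delta,\qquad\max_{i,j}|G_{ij}(t)-m\mathbf 1_{i=j}|\le\delta .
\]
\end{proposition}

\subsection{Choice of parameters}

It suffices to prove, under~\eqref{eq:norm}, that
\begin{equation}\label{eq:core}
sx^2\le c\eps^5\quad\Longrightarrow\quad\P\Big[\sup_t\lmax(Z_t)>2+\eps\Big]\le\tfrac12e^{-x}.
\end{equation}
Theorem~\ref{thm:main} then follows by applying this to $Z$ and $-Z$, with $\sigma$ replaced by $\max(\sigma,c^{-1}\eps^{-5}bx^2)$.

Let $c_0$ be a small absolute constant and $C_2$ a large one. Set
\begin{gather*}
\tau=\sqrt{\eps/2},\qquad u_0=2+\tau^2,\qquad p=C_2\big(x+\log(1/\tau)\big),\qquad\beta=p/\tau^2,\\
\eta=c_0\tau^3/\beta,\qquad\gamma=\tau\eta/8,\qquad\delta=c_0\tau^3\eta .
\end{gather*}
Then $1\le\beta\le1/\eta$ and $\gamma\le\tau^2$. We also have $p^2\le CC_2^2x^2/\tau$. Choosing $c$ in~\eqref{eq:core} after $c_0$ and $C_2$, we can therefore make $sp^2/\tau^9$ as small as we wish. In particular, we may assume that $2C_1sp/\tau\le\delta$, that $s\le\delta$, and that $s/(\tau^4\eta)$ is smaller than any prescribed constant.

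For $z=u+\ii\eta$ with $u\ge u_0$, we have $|m(z)|\le m(u)\le1/(1+\tau)$. Hence
\begin{equation}\label{eq:edge}
|m(z)|^2\le1-\tau/2,\qquad\kappa\le2/\tau,\qquad\Re m(z)\le m(u).
\end{equation}
Apply Proposition~\ref{prop:G} at the points $u+\ii\eta$, where $u$ runs over a grid of mesh at most $\tau\delta/4$ in $[u_0,5]$. The grid has at most $Cp\tau^{-9}$ points. Let $T$ be the minimum of the corresponding times $T_z$ and of the first time at which $\lmax(Z_t)>2+\eps$.

Call a pair $(X,D)$ \emph{admissible} if $D=D_t$ and $X=Z_{t-}+hH_{ij}$ for some finite $0<t\le T$, some $i\ne j$ and some $|h|\le s$. By~\eqref{eq:m} and~\eqref{eq:edge}, an admissible pair satisfies the hypotheses of Lemma~\ref{lem:compare} at every point $u+\ii\eta$ with $u\in[u_0,5]$. Indeed, one can take for $G$ the left limit $G_{t-}$ at the nearest grid point. We have
\[
(1-\tau/2)(1+\tau/8)\le1-3\tau/8\qquad\text{and}\qquad\kappa\delta\le16c_0\tau\gamma .
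\]
For small $c_0$, the lemma thus gives
\begin{equation}\label{eq:local}
|w^*R(u+\ii\eta)w-m(u+\ii\eta)|\le\gamma(1-\tau/3),\qquad u\in[u_0,5],
\end{equation}
for unit vectors $w$ with at most two nonzero coordinates. Here and below,
\[
R(z)=\big(z-X-(m(z)+\gamma)D\big)^{-1}.
\]

\subsection{The potential}

Consider the self-adjoint operator on $\C^n\oplus L^2(\rho;\C^n)$ given by
\[
(w,\varphi)\longmapsto\Big((X+\gamma D)w+D^{1/2}\!\int\varphi\,d\rho,\ \ y\mapsto D^{1/2}w+y\varphi(y)\Big).
\]
By the Schur complement formula, $R(z)$ is the compression of its resolvent to $\C^n$. Thus $R(z)=\int(z-u)^{-1}\mu(du)$ for a spectral measure $\mu$. This measure has no mass above $\max(\lmax(X)+\gamma,2)+1$, which is at most $5$ for admissible pairs.

Let $f(u)=e^{\beta u}$ and define
\[
F(X,D)=\frac1{2\pi\ii}\oint f(z)\,\partial_z\log\det R(z)^{-1}\,dz,
\]
where the contour is a sufficiently large circle. This function is real and smooth. An integration by parts shows that its derivative with respect to any parameter is
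\[
\partial F=-\frac1{2\pi\ii}\oint f'(z)\tr\big(R\,\partial R^{-1}\big)\,dz .
\]
Write $\partial_H$ for the derivative with respect to $X$ in a symmetric direction $H$. Cauchy's formula gives
\begin{align}
\partial_H^2F&=\iint f'[u,y]\,\tr\big(\mu(du)H\mu(dy)H\big),\label{eq:d2}\\
\partial_{D_{ii}}F&=\int\chi(u)\,\mu_{ii}(du),\qquad\chi(u)=\gamma f'(u)+\int f'[u,y]\,\rho(dy).\label{eq:dD}
\end{align}
Since $f'[u,y]=\beta^2\int_0^1e^{\beta(vu+(1-v)y)}dv$, we have $\chi>0$ and $0\le\chi'\le\beta\chi$. Moreover,
\begin{equation}\label{eq:chi}
\chi(u)\ge(m(u)+\gamma)f'(u)-f'(2)\quad(u>2),\qquad\chi(u_0)\le2\beta f'(u_0).
\end{equation}

We need two bounds on $F$ itself. Replace $m$ by $\vartheta m$ in its definition, where $0\le\vartheta\le1$, and let $\mu^\vartheta$ be the corresponding spectral measure. The value at $\vartheta=0$ is $\tr e^{\beta(X+\gamma D)}$. The derivative in $\vartheta$ is
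\[
\sum_iD_{ii}\iint f'[u,y]\,\rho(dy)\,\mu^\vartheta_{ii}(du)\ge0 .
\]
When $X=0$ and $D=1$, the function $z-\gamma-\vartheta m(z)$ is positive for real $z>2+\gamma$. So in this case $\mu^\vartheta$ has no mass above $u_0$. Consequently
\begin{equation}\label{eq:Fbounds}
F(X,D)\ge e^{\beta\lmax(X)},\qquad F(0,1)\le2n\beta^2e^{\beta u_0}.
\end{equation}

\subsection{A supermartingale property}

Fix $i\ne j$ and write
\[
H=H_{ij},\qquad\mu^\circ=\mu_{ii}+\mu_{jj},\qquad\Theta(X,D)=(\partial_{D_{ii}}+\partial_{D_{jj}})F=\int\chi\,d\mu^\circ .
\]
When the entry $Z_{ij}$ moves, $D_{ii}$ and $D_{jj}$ decrease. The next lemma says that this decrease pays for the It\^o correction, up to a term that comes from the bulk of the spectrum.

\begin{lemma}\label{lem:drift}
For finite $0<t\le T$ and $|h|\le s$,
\[
\tfrac12\partial_H^2F(Z_{t-}+hH,D_t)\le\Theta(Z_{t-},D_t)+Cf'(u_0)/\eta .
\]
\end{lemma}

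\begin{proof}
Let $(X,D)$ be admissible. In the notation of Lemma~\ref{lem:hess},
\[
w^*\mathcal K(u)w=\Re\big(w^*R(u+\ii\eta)w\big)-\tfrac{\beta\eta}2\Im\big(w^*R(u+\ii\eta)w\big).
\]
Let $u\in[u_0,5]$. By~\eqref{eq:edge} and~\eqref{eq:local}, the largest eigenvalue of the $\{i,j\}$ block of $\mathcal K(u)$ is at most
\[
m(u)+\gamma(1-\tau/3)+\tfrac{\beta\eta}2(\omega+\gamma)\le m(u)+\gamma(1-\tau/4)\le(1-\tau\gamma/8)(m(u)+\gamma).
\]
Here we used $\frac{\beta\eta}2(\omega+\gamma)\le\frac12c_0\tau^3\kappa\eta\le8c_0\tau\gamma$ and $m(u)+\gamma\le2$. For $u<u_0$, we use only $k\le1/\eta$. The matrix $H^2$ is the projection onto the coordinates $i,j$. Hence~\eqref{eq:d2}, Lemma~\ref{lem:hess} and~\eqref{eq:chi} give
\begin{equation}\label{eq:strict}
\tfrac12\partial_H^2F(X,D)\le(1-\tau\gamma/8)\,\Theta(X,D)+4f'(u_0)/\eta .
\end{equation}

It remains to bound the variation of $\Theta$ along the direction $H$. We have
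\[
|\partial_H\Theta|=\Big|\iint\chi[u,y]\,\tr\big(H^2\mu(du)H\mu(dy)\big)\Big|\le\iint\chi[u,y]\,\mu^\circ(du)\mu^\circ(dy).
\]
For $y\le u$,
\[
\chi[u,y]\le\chi(u)\min\Big(\beta,\frac1{u-y}\Big)\le\frac{2\chi(u)}{\sqrt{(u-y)^2+\eta^2}} .
\]
If $u\in[u_0,5]$, then~\eqref{eq:local} gives
\[
\int\frac{\mu^\circ(dy)}{(u-y)^2+\eta^2}=\frac{|\Im(R_{ii}+R_{jj})(u+\ii\eta)|}\eta\le2\kappa\le\frac4\tau .
\]
We use the Cauchy--Schwarz inequality in $y$ when $u\ge u_0$. When $u<u_0$, we use $\chi[u,y]\le\beta\chi(u_0)$. This yields
\[
|\partial_H\Theta|\le C\tau^{-1/2}\Theta+C\beta^2f'(u_0).
\]
The whole segment from $Z_{t-}$ to $Z_{t-}+hH$ is admissible, so Gronwall's lemma gives
\[
\Theta(Z_{t-}+hH,D_t)\le e^{Cs/\sqrt\tau}\big(\Theta(Z_{t-},D_t)+Cs\beta^2f'(u_0)\big).
\]
Our parameters satisfy $Cs/\sqrt\tau\le\tau\gamma/8$ and $s\beta^2\le1/\eta$. Combining this with~\eqref{eq:strict} proves the lemma.
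\end{proof}

We now apply It\^o's formula to $F_t=F(Z_t,D_t)$. Distinct entries have orthogonal continuous parts and no common jumps. By Taylor's formula, the compensator of $F_t$ is therefore
\[
\sum_{i<j}\iint\Big(\int_0^1(1-v)\,\partial^2_{H_{ij}}F(Z_{t-}+vhH_{ij},D_t)\,dv-\Theta_{ij}(Z_{t-},D_t)\Big)\pi_{ij}(dt,dh),
\]
where $\Theta_{ij}$ is the function $\Theta$ associated with the pair $i,j$. By Lemma~\ref{lem:drift}, the process
\[
F_t+C\eta^{-1}f'(u_0)\tr D_t,
\]
stopped at $T$, is a nonnegative local supermartingale. By~\eqref{eq:Fbounds}, its initial value is at most $Cn\eta^{-2}e^{\beta u_0}$.

If all the times $T_z$ are infinite and $\sup_t\lmax(Z_t)>2+\eps$, then $T<\infty$ and
\[
F_T\ge e^{\beta(2+\eps)}=e^{\beta u_0+p}.
\]
The maximal inequality for nonnegative supermartingales gives
\[
\P\Big[\sup_t\lmax(Z_t)>2+\eps\Big]\le Cp\tau^{-9}n^2e^{-p}+Cn\eta^{-2}e^{-p}\le Cn^2p^2\tau^{-10}e^{-p}.
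\]
Since $x\ge\log n$, this is at most $e^{-x}/2$ when $C_2$ is large enough. This proves~\eqref{eq:core}, and Theorem~\ref{thm:main}.\qed

\subsection{Proof of Theorem~\ref{thm:semi}}

Choose $\sigma=(1+o(1))\sigma_n$ so that $\sigma(Z_t)\le\sigma$ with probability tending to one, and normalize as in~\eqref{eq:norm}. Then $\|D_t\|\to0$ in probability.

Fix $z$ with $0<\Im z\le1$. Apply Proposition~\ref{prop:G} with $p=3\log n$ and $\delta=C_1\kappa sp$, which tends to $0$. It gives $\|G_t^{-1}-(z-Z_t)\|\to0$, and hence $n^{-1}\tr(z-Z_t)^{-1}\to m(z)$, in probability. This proves the semicircle law. That law forces eigenvalues near $-2$ and near $2$, and Theorem~\ref{thm:main} excludes outliers.\qed

\section{Proof of Proposition~\ref{prop:G}}\label{app:G}

We take $C_1\ge8$, so that $8s\le\delta\le\eta/16$.

\paragraph{Construction.}
Let $\Pi$ be the radial retraction onto the operator norm ball of radius $\eta/4$. Define a continuous complex symmetric process $E$ by
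\begin{gather}
M_t=z-Z_t-mD_t+\Pi(E_t),\notag\\
E_t=\sum_{i<j}\int_0^t\!\!\int H_{ij}\big[(M_{r-}-hH_{ij})^{-1}-m\big]H_{ij}\,\pi_{ij}(dr,dh).\label{eq:E}
\end{gather}
For every value of $E$ we have $\Im(M-hH_{ij})\succeq3\eta/4$. The integrand is therefore bounded and Lipschitz in $E$, and pathwise Picard iteration gives a unique adapted solution.

Put $G_t=M_t^{-1}$. Since $M_0=z-m=1/m$, we have $G_0=m$. Let $T_z$ be the first time at which $\max_{i,j}|G_{ij}-m\mathbf 1_{i=j}|\ge\delta$. From now on, all processes are stopped at $T_z$.

Fix $t\le T_z$, and write $H=H_{ij}$, $G=G_{t-}$ and $G^h=(M_{t-}-hH)^{-1}$. Let $g$ and $J$ be the $\{i,j\}$ blocks of $G$ and $H$. Then $\|g\|\le2$. The corresponding block of $G^h$ is $g(1-hJg)^{-1}$, which has norm at most $4$ and differs from $g$ by at most $8s\le\delta$.

It follows that the integrand in~\eqref{eq:E} is supported on this block and has entries at most $2\delta$ in modulus. Since $V_t\preceq1$, every row and every column of $E_t$ has $\ell_1$ norm at most $4\delta$. Hence $\|E_t\|\le4\delta\le\eta/4$, and $\Pi(E_t)=E_t$. This proves the two bounds in the proposition. It remains to estimate $\P[T_z<\infty]$.

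\paragraph{The process $G$ is a martingale.}
We have $\sum_{i<j}H_{ij}^2\,dS_{ij}=dV$, so
\[
dM=-dZ+\sum_{i<j}\int HG^hH\,\pi_{ij}(dt,dh).
\]
The resolvent identity reads
\begin{equation}\label{eq:res}
G^h-G=G\big(hH+h^2HG^hH\big)G .
\end{equation}
Apply It\^o's formula to $M^{-1}$. The continuous second-order terms and the compensated jump corrections contribute the drift $\sum_{i<j}\int GHG^hHG\,\pi_{ij}(dt,dh)$. The finite variation part of $M$ contributes its opposite. Thus $G$ is a local martingale. It is bounded, so it is a martingale.

\paragraph{Its quadratic variation.}
For $t<T_z$, the Ward identity~\eqref{eq:ward} gives
\[
\|G_te_k\|^2\le\frac4{3\eta}(\omega+\delta)\le2\kappa .
\]
A jump at $T_z$ multiplies this norm by at most $1+s\|G_{T_z}\|\le2$. Therefore $\|G_te_k\|^2\le8\kappa$ at all times. Since $G$ is symmetric, the same holds for its rows.

By~\eqref{eq:res}, a jump of size $h$ in the entry $ij$ changes $G_{kl}$ by at most
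\[
C|h|\big(|G_{ki}G_{lj}|+|G_{kj}G_{li}|+s|G_{ki}G_{li}|+s|G_{kj}G_{lj}|\big)\le Cs .
\]
The continuous martingale part of $G_{kl}$ is $\sum_{i<j}\int(G_{ki}G_{lj}+G_{kj}G_{li})\,dZ^c_{ij}$. Given a stopping time $U$, set $\Gamma_k=\sum_i\sup_{t\ge U}|G_{ki}(t)|^2$. Then
\begin{align*}
\inr{G_{kl}}_\infty-\inr{G_{kl}}_U&\le C\sum_{i\ne j}\int_U^\infty\big(|G_{ki}|^2|G_{lj}|^2+s^2|G_{ki}|^2|G_{li}|^2\big)\,dS_{ij}\\
&\le Cs^2\,\Gamma_k\Gamma_l .
\end{align*}
We used $S_{ij}\le s^2$ for the first term and $\sum_jS_{ij}\le1$ for the second. This estimate is pathwise, so it does not matter how the profile was chosen.

By Lemma~\ref{lem:energy} and the Cauchy--Schwarz inequality, $\E[\Gamma_k\Gamma_l\mid\cF_U]\le C\kappa^2$. Lemma~\ref{lem:JN} therefore applies to $G_{kl}$ with $a=C\kappa s$. For $C_1$ large enough, it gives
\[
\P\Big[\sup_t|G_{kl}(t)-m\mathbf 1_{k=l}|\ge\delta\Big]\le e^{-p}.
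\]
A union bound over $k,l$ completes the proof.\qed

\section{Proof of Theorem~\ref{thm:cont} and Proposition~\ref{prop:lower}}\label{app:cont}

\subsection{Reduction to a graph of small degree}

By stopping and scaling, assume that $b=1$ and that the two constraints hold at all times. It suffices to obtain a failure probability $Ce^{-x}$, since we can then shift $x$ by a constant. Increasing $\sigma$ if necessary, assume that $\sigma\ge\sqrt x$. If $\sigma\ge x^2$, Theorem~\ref{thm:main} already gives the result. So let $\sqrt x\le\sigma\le x^2$, and put $L=\log x$.

Say that the edge $ij$ \emph{opens} when $S_{ij}$ reaches $x^{-4}$. Stop each entry when its edge opens. Theorem~\ref{thm:main} with $b=x^{-2}$ bounds the norm of the resulting martingale by $C\sigma$, outside an event of probability $e^{-x}$. We subtract this martingale and keep the notation $Z$ and $V$ for the remainder.

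Now $Z_{ij}$ vanishes until the edge $ij$ opens. The graph of open edges has maximal degree at most $\Delta=\lfloor x^8\rfloor$. We order the edges by opening time, breaking ties by a fixed rule. At each vertex, the incident edges receive the numbers $1,\dots,\Delta$ in this order.

\subsection{Small submatrices}

\begin{lemma}\label{lem:small}
With probability at least $1-2e^{-x}$, we have
\[
\|(Z_t)_{JJ}\|\le C\sigma\sqrt L\,(\log N)^2
\]
for all $t$, all $N\ge2$ and all $J$ with $|J|\le N$.
\end{lemma}

\begin{proof}
A \emph{pattern} of size $k$ consists of a vertex $o\in\{1,\dots,n\}$ and a rooted plane tree with $k$ nodes. Each edge of the tree carries a number in $\{1,\dots,\Delta\}$, and each node carries a nonzero label in $\{0,\pm1\}^2$. There are at most $n(32\Delta)^k$ patterns of size $k$.

Place the root at $o$. Once a node has been placed at a vertex $i$, place each of its children at the other end of the edge at $i$ with the prescribed number, as soon as that edge is open. The labels of the nodes placed by time $t$ define two adapted vectors $u_t,v_t\in\{0,\pm1\}^n$. If two nodes are ever placed at the same vertex, set both vectors to zero from then on.

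Let $k_1$ and $k_2$ be the numbers of nodes whose first, respectively second, label is nonzero. Then $k\le2\max(k_1,k_2)$. A vertex receives at most one label over time. Hence the continuous martingale $\int u_{t-}^\top\,dZ_t\,v_{t-}$ has quadratic variation at most
\[
Q=2\min\big(k_1k_2,\ \sigma^2k_1,\ \sigma^2k_2\big).
\]
Its supremum exceeds $\sqrt{2Qy}$ in absolute value with probability at most $2e^{-y}$. Take $y=2x+k\log(64\Delta)$ and sum over all patterns. Using $x\le\sigma^2$, we find that with probability at least $1-2e^{-x}$, every pattern satisfies
\begin{equation}\label{eq:pattern}
\sup_t\Big|\int_0^tu_{r-}^\top\,dZ_r\,v_{r-}\Big|\le C\sigma\sqrt L\,\sqrt{k_1k_2}.
\end{equation}

We work on this event. Let $\alpha_N$ be the smallest constant such that $|u^\top Z_tv|\le\alpha_N\|u\|\|v\|$ for all $t$ and all $u,v\in\{0,\pm1\}^n$ whose supports have a union $J$ of size at most $N$. Then $\alpha_1=0$. We claim that
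\begin{equation}\label{eq:double}
\alpha_N\le\alpha_{\lfloor N/2\rfloor}+C\sigma\sqrt L .
\end{equation}
By the Cauchy--Schwarz inequality, we may assume that $J$ is connected at time $t$. Add the edges inside $J$ in their order, and keep those that merge two components. They form a spanning tree. Now undo these mergers in reverse order, always following the larger of the two components, until a single vertex $o$ remains.

Forward in time, the component of $o$ absorbs disjoint sets $J_1,\dots,J_l$ at times $t_1,\dots,t_l$. Each of these sets has size at most $N/2$. The spanning tree, rooted at $o$ and labelled by $(u,v)$, is a pattern. The vertices that it has reached at a given time are exactly the component of $o$ in $J$ at that time.

An entry moves only when its edge is open. Every increment inside $J$ therefore occurs either in the component of $o$, or inside some $J_a$ before time $t_a$. Hence
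\[
u^\top Z_tv=\int_0^tu_{r-}^\top\,dZ_r\,v_{r-}+\sum_{a=1}^lu_{J_a}^\top Z_{t_a}v_{J_a},
\]
where $u_{J_a}$ and $v_{J_a}$ are the restrictions to $J_a$. This identity is pathwise, since the integrands are piecewise constant. Together with~\eqref{eq:pattern} and the Cauchy--Schwarz inequality, it proves~\eqref{eq:double}. Thus $\alpha_N\le C\sigma\sqrt L\log N$.

Finally, consider a unit vector on $J$ whose absolute values, in decreasing order, are $w_1\ge\dots\ge w_N$. Set $w_{N+1}=0$. The vector is a combination of normalized $\{0,\pm1\}$ vectors with nonnegative coefficients $(w_k-w_{k+1})\sqrt k$. These coefficients sum to
\[
\sum_kw_k\big(\sqrt k-\sqrt{k-1}\big)\le\sqrt{1+\log N}.
\]
Therefore $\|(Z_t)_{JJ}\|\le(1+\log N)\alpha_N$.
\end{proof}

\subsection{From small submatrices to the norm}

Let $r=\lceil L\rceil$ and $N=(1+\Delta)^r$, so that $\log N\le CL^2$. Set $A=C\sigma L^{9/2}\ge\sigma$, with $C$ large. Let $T$ be the first time at which a principal submatrix of size at most $N$ has norm at least $A$. By Lemma~\ref{lem:small}, $\P[T<\infty]\le2e^{-x}$.

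Put $Y_t=Z_t-V_t/A$, and let $\mu$ be the projection-valued spectral measure of $Y_t$. A ball of radius $r$ in the graph has at most $N$ vertices. So for $t\le T$ we have $\|Y_t^re_i\|\le(2A)^r$, and consequently
\[
\mu_{ii}\big(\{|y|>16A\}\big)\le64^{-r}\le x^{-4}\qquad\text{for every } i .
\]

Apply Lemma~\ref{lem:hess} with $\beta=x/A$ and $\eta=1/\beta$. In this case $k\le\beta$ everywhere, and $k(v)\le1/(8A)$ for $v\ge16A$. For $u\ge32A$, every $2\times2$ principal block of $\mathcal K(u)$ is therefore at most
\[
\frac1{8A}+2\beta x^{-4}\le\frac1A .
\]
The second derivative of $\tr e^{\beta Y}$ is given by the right-hand side of~\eqref{eq:d2}. It follows that
\[
\tfrac12\partial_{H_{ij}}^2\tr e^{\beta Y}\le\frac1A\int f'\,d(\mu_{ii}+\mu_{jj})+2\beta^2e^{32x}.
\]
In It\^o's formula, the first term is cancelled by the drift coming from $-V_t/A$. The total contribution of the second is at most $n\sigma^2\beta^2e^{32x}\le nx^2e^{32x}$. The maximal inequality gives
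\[
\P\Big[\sup_{t\le T}\lmax(Y_t)>37A\Big]\le2nx^2e^{-5x}\le e^{-x}.
\]
Since $Z_t\preceq Y_t+A$, and the same argument applies to $-Z$, we obtain $\sup_t\|Z_t\|\le38A$ outside an event of probability $4e^{-x}$. This proves the tail bound in Theorem~\ref{thm:cont}. The bound on the expectation follows by integration.\qed

\subsection{Proof of Proposition~\ref{prop:lower}}

Let $\ell=\lfloor\log_2\log n\rfloor$ and $y=\sqrt{\log n/(4\ell)}$. For a set $B$ of indices, define
\[
q(B)=\frac1{|B|}\sum_{i,j\in B}Z_{ij},
\]
which is at most $\|Z\|$. Start with $n$ blocks of size one, and perform $\ell$ rounds of unit duration.

In each round, pair up the surviving blocks, discarding one if their number is odd. For each pair $B,B'$, run independent standard Brownian motions on all the entries between $B$ and $B'$. At the end of the round,
\[
q(B\cup B')=\tfrac12\big(q(B)+q(B')\big)+\xi,
\]
where $\xi$ is standard normal. These variables are independent for different pairs. The block $B\cup B'$ survives if $\xi\ge y$, which has probability at least $e^{-y^2}$ for large $n$.

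Each entry runs at most once, and each row has at most $2^\ell\le\log n$ active entries. So the constraints on $\sigma_*$ and $\sigma$ hold at time $t=\ell$. For large $n$, we have $n(e^{-y^2}/4)^\ell\ge\sqrt n$. The binomial Chernoff bound then shows that, with probability tending to one, each round multiplies the number of blocks by at least $e^{-y^2}/4$. In that case some block survives all the rounds, and it satisfies
\[
q(B)\ge\ell y=\tfrac12\sqrt{\ell\log n}\ge\tfrac12\sqrt{\log n\,\log\log n}.
\]
This completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{AW} R.~Ahlswede and A.~Winter. Strong converse for identification via quantum channels. \emph{IEEE Trans. Inform. Theory} 48 (2002), 569--579.

\bibitem{BGM} E.~Bacry, S.~Ga\"iffas and J.-F.~Muzy. Concentration inequalities for matrix martingales in continuous time. \emph{Probab. Theory Related Fields} 170 (2018), 525--553.

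\bibitem{BBvH} A.~S.~Bandeira, M.~T.~Boedihardjo and R.~van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.} 234 (2023), 419--487.

\bibitem{BKNPW} A.~S.~Bandeira, D.~Kunisky, P.~Nizi\'c-Nikolac, L.~Pesenti and R.~Wang. Matrix concentration and equivalent operators on Fock spaces. arXiv:2610.01982, 2026.

\bibitem{BvH} A.~S.~Bandeira and R.~van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. \emph{Ann. Probab.} 44 (2016), 2479--2506.

\bibitem{BHY} R.~Bauerschmidt, J.~Huang and H.-T.~Yau. Local Kesten--McKay law for random regular graphs. \emph{Comm. Math. Phys.} 369 (2019), 523--636.

\bibitem{BBK} F.~Benaych-Georges, C.~Bordenave and A.~Knowles. Spectral radii of sparse random matrices. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020), 2141--2161.

\bibitem{BL} Y.~Bilu and N.~Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica} 26 (2006), 495--519.

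\bibitem{BrvH} T.~Brailovskaya and R.~van Handel. Universality and sharp matrix concentration inequalities. \emph{Geom. Funct. Anal.} 34 (2024), 1734--1838.

\bibitem{DM} C.~Dellacherie and P.-A.~Meyer. \emph{Probabilities and Potential B}. North-Holland, 1982.

\bibitem{GNT} F.~G\"otze, A.~Naumov and A.~Tikhomirov. Limit theorems for two classes of random matrices with dependent entries. \emph{Theory Probab. Appl.} 59 (2015), 23--39.

\bibitem{JS} J.~Jacod and A.~N.~Shiryaev. \emph{Limit Theorems for Stochastic Processes}. Second edition, Springer, 2003.

\bibitem{Latala} R.~Lata{\l}a. Some estimates of norms of random matrices. \emph{Proc. Amer. Math. Soc.} 133 (2005), 1273--1282.

\bibitem{LvHY} R.~Lata{\l}a, R.~van Handel and P.~Youssef. The dimension-free structure of nonhomogeneous random matrices. \emph{Invent. Math.} 214 (2018), 1031--1080.

\bibitem{Oliveira} R.~I.~Oliveira. Concentration of the adjacency matrix and of the Laplacian in random graphs with independent edges. arXiv:0911.0600, 2009.

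\bibitem{Seginer} Y.~Seginer. The expected norm of random matrices. \emph{Combin. Probab. Comput.} 9 (2000), 149--166.

\bibitem{Tropp11} J.~A.~Tropp. Freedman's inequality for matrix martingales. \emph{Electron. Commun. Probab.} 16 (2011), 262--270.

\bibitem{Tropp12} J.~A.~Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12 (2012), 389--434.

\bibitem{Tropp26} J.~A.~Tropp. Comparison theorems for the extreme eigenvalues of a random symmetric matrix. arXiv:2603.04365, 2026.

\bibitem{vSW} P.~von Soosten and S.~Warzel. Random characteristics for Wigner matrices. \emph{Electron. Commun. Probab.} 24 (2019), paper no.~75.

\end{thebibliography}

\end{document}
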